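\documentclass[a4paper,reqno,10pt,oneside]{amsart}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Rb}{\mathcal R}
\newcommand{\Oc}{\mathcal O_c}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\begin{document}
\title[The magnetic Faber--Krahn problem in three dimensions]{The magnetic Faber--Krahn problem in three dimensions\\ and a related overdetermined problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

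\begin{abstract}
We consider the problem of minimizing the first Dirichlet eigenvalue of the Laplacian with a constant magnetic field among the open subsets of $\R^3$ of given volume. For every field strength and every volume we prove that an optimal set exists and is unique up to translations and sets of zero capacity. It is a uniformly convex body of revolution with analytic boundary, elongated along the field, and it is characterized as the only stable symmetric solution of an overdetermined problem. This answers in dimension three a question of Erd\H os, and settles the existence and symmetry problems left open by Baur. We also determine the optimal eigenvalue and the optimal shape in the strong field limit.
\end{abstract}
\maketitle

\section{Introduction}
Let $B>0$ and write the points of $\R^3$ as $x=(x',z)$, with $x'=(x_1,x_2)$ and $r:=|x'|$. Let $A(x):=\frac B2(-x_2,x_1,0)$ be the vector potential of the constant field $(0,0,B)$, and let $\nabla_A:=\nabla+iA$. For an open set $\Omega\subset\R^3$ of finite measure, the number
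$$
\lambda_1(\Omega,B):=\inf\Big\{\int|\nabla_A\psi|^2\,dx;\ \psi\in C_c^\infty(\Omega;\mathbb C),\ \int|\psi|^2\,dx=1\Big\}
$$
is the first eigenvalue of the magnetic Dirichlet Laplacian, that is, the ground state energy of a charged particle confined to $\Omega$. Given $c>0$, we are concerned with the Faber--Krahn problem
\begin{equation}\label{FK}
\inf\{\lambda_1(\Omega,B);\ \Omega\subset\R^3\text{ open},\ |\Omega|\le c\}.
\end{equation}

Without the field the solution is a ball. In the plane, Erd\H os \cite{E1} proved in 1996 that the disk remains optimal for every $B$ (see \cite{GJM} for a quantitative version). In \cite[Sect.~2.7]{E2} he pointed out that the minimizing domain is unknown in dimension three and higher. Problem \eqref{FK} was recently studied by Baur \cite{Ba}. He showed that balls are no longer optimal, obtained quasi-open minimizers inside a bounded box, and computed optimal shapes numerically. The existence of a minimizer in the whole space and the axial symmetry seen in the computations are left open in \cite{Ba}, and to our knowledge nothing was proved about uniqueness or convexity. Our main result settles these four questions.

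We call a set, or a function, \emph{symmetric} if it is invariant under the orthogonal transformations of $x'$ and under $z\mapsto-z$.

\begin{theorem}\label{main1}
Let $B>0$ and $c>0$. There exists a bounded domain $\Omega^*=\Omega^*_{B,c}$ with $|\Omega^*|=c$ such that
$$
\lambda_1(\Omega,B)\ge\lambda_1(\Omega^*,B)\qquad\text{for every open set $\Omega\subset\R^3$ with $|\Omega|\le c$.}
$$
Equality holds if and only if $\Omega$ is a translate of $\Omega^*$, up to a set of zero capacity. Moreover:
\begin{itemize}
\item[(i)] $\Omega^*$ is symmetric;
\item[(ii)] $\Omega^*$ is convex, and $\partial\Omega^*$ is an analytic surface with positive principal curvatures;
\item[(iii)] $|x|$ decreases strictly along each meridian of $\partial\Omega^*$, from the pole to the equator.
\end{itemize}
\end{theorem}

We have no closed formula for $\Omega^*$, but we can identify it through the overdetermined problem
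\begin{equation}\label{over}
\begin{cases}
-\Delta u+b^2r^2u=u,\quad u>0&\text{in $\Omega$},\\
u=0,\quad\partial_\nu u=-1&\text{on $\partial\Omega$},
\end{cases}
\end{equation}
where $b\ge0$ and $\Omega$ is a bounded domain of class $C^{2,\alpha}$. By \cite{KN}, $\partial\Omega$ is then analytic and $u\in C^\infty(\overline\Omega)$. Since $\Omega$ determines $u$, we also refer to $\Omega$ as a solution. Let $H$ be the sum of the principal curvatures of $\partial\Omega$, and let $\sigma_1<\sigma_2\le\sigma_3\le\dots$ be the eigenvalues, with respect to $L^2(\Omega)$, of
$$
Q(\phi):=\int_\Omega\big(|\nabla\phi|^2+(b^2r^2-1)\phi^2\big)\,dx+\int_{\partial\Omega}H\phi^2\,d\sigma,\qquad\phi\in H^1(\Omega).
$$
By a \emph{stable solution} we mean a symmetric solution of \eqref{over} with $\sigma_2\ge0$. One negative direction is allowed because of the volume constraint.

\begin{theorem}\label{main2}
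Problem \eqref{over} has exactly one stable solution $\Omega_b$ if $0\le b<\frac12$, and none if $b\ge\frac12$. The domains $\Omega_b$ form a $C^1$ curve which starts from the ball of radius $\pi$, and $|\Omega_b|$ is strictly increasing. Given $B,c>0$, there is a unique $b\in\left]0,\frac12\right[$ such that $(2b)^{3/2}|\Omega_b|=B^{3/2}c$, and for this $b$
$$
\Omega^*_{B,c}=\sqrt{2b/B}\;\Omega_b,\qquad\lambda_1(\Omega^*_{B,c},B)=\frac B{2b}.
$$
\end{theorem}

For strong fields, Baur found the best cylinder of unit volume. Assuming that minimizers exist and are convex, he deduced that their diameter lies between multiples of $B/\log B$ and of $B$. We obtain the exact behaviour.

\begin{theorem}\label{main3}
Let $c=1$, $R_B:=\big(\frac{6\log B}B\big)^{1/2}$ and $h_B:=\frac B{6\pi\log B}$. Then, as $B\to+\infty$,
$$
\lambda_1(\Omega^*_{B,1},B)=B+36\pi^4\,\frac{(\log B)^2}{B^2}\,(1+o(1)),
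$$
and the image of $\Omega^*_{B,1}$ under $(x',z)\mapsto(x'/R_B,z/h_B)$ converges to the cylinder $\{r<1,\ |z|<\frac12\}$ in the Hausdorff distance.
\end{theorem}

Let us describe the proofs and their sources. A first obstacle is that \eqref{FK} is not scale invariant, because a dilation changes the field: $\lambda_1(t\Omega,t^{-2}B)=t^{-2}\lambda_1(\Omega,B)$. Caldiroli, Iacopetti and Pacella \cite{CIP} met the same obstacle for the torsional energy in an infinite cylinder. They replaced dilations by stretchings along the axis \cite[Lemma 5.1]{CIP}, and obtained compactness from Steiner symmetrization in that direction. We apply their idea along the magnetic field. It yields an inequality free of the volume constraint (Lemma \ref{stretch}), from which we deduce that minimizers are bounded, connected and stable.

A second obstacle is that magnetic eigenfunctions are complex valued. We pass to a real problem by using the planar rearrangement inequality of \cite{E1} on each horizontal slice. We need it in the one-sided form given by Wu and Zhang \cite[Lemma 2.1]{WZ}, who used it to prove the axial symmetry of magnetopolaron ground states.

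The main work is the proof of uniqueness. We show that stable solutions are nondegenerate and continue them to $b=0$, following a scheme used for semilinear equations in \cite{Li,DGP,FL}. The nodal line arguments that work in the plane do not exclude a toroidal nodal domain around the equator. To rule it out we prove a correlation inequality for solutions of the linearized problem, based on the total positivity of the heat semigroup, and show that it is incompatible with the identities generated by dilations and by axial translations. Convexity is then carried along the curve by a continuity argument in the spirit of \cite{CF}.

\begin{remark}
The proof uses the fact that there are two directions orthogonal to the field and one parallel to it. We make no claim in dimension four or higher.
\end{remark}

The sections are arranged in the following way. Sect.~\ref{S:prel} contains the order properties of the semigroup, and Sect.~\ref{S:symm} the reduction to a real problem. In Sect.~\ref{S:exist} we solve that problem and show that its minimizers are stable solutions of \eqref{over}. Nondegeneracy is proved in Sect.~\ref{S:nondeg}. Theorems \ref{main1} and \ref{main2} are proved in Sect.~\ref{S:unique}, and Theorem \ref{main3} in Sect.~\ref{S:strong}.

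\medskip
The following notation is used throughout.
\begin{itemize}
\item $V:=b^2r^2$ and $\gamma:=e^{-br^2/2}$; in Sect.~\ref{S:symm}, \ref{S:exist} and \ref{S:strong} we take $b=B/2$;
\item $t_\pm:=\max\{\pm t,0\}$, and $\chi_E$ is the characteristic function of $E$;
\item $\nu$ is the outer unit normal, and $u_r$, $u_z$, $u_{x_1}$ are partial derivatives;
\item $E^\sharp$ is obtained by replacing each horizontal slice of $E$ with the open disk of the same area centered on the $z$-axis; for $w\ge0$, $w^\sharp(\cdot,z)$ is the symmetric decreasing rearrangement of $w(\cdot,z)$.
\end{itemize}

\section{Preliminaries on the functional setting and total positivity}\label{S:prel}

Let $X:=\{w\in H^1(\R^3;\R);\ \int Vw^2<\infty\}$ and $\nabla_\gamma w:=\gamma\nabla(w/\gamma)=\nabla w+b\,(x',0)\,w$. An integration by parts gives
\begin{equation}\label{energy}
\E(w):=\int\big(|\nabla w|^2+Vw^2\big)\,dx=\int\big(|\nabla_\gamma w|^2+2b\,w^2\big)\,dx,\qquad w\in X.
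\end{equation}
If $b=B/2$, then $\E(w)=\int|\nabla_Aw|^2$ for real $w$. For a measurable set $E$ we put
$$
X(E):=\{w\in X;\ w=0\text{ a.e. outside }E\},\qquad\mu(E):=\inf\{\E(w);\ w\in X(E),\ \|w\|_{L^2}=1\}.
$$
Let $S_E$ be the self-adjoint operator defined by $\E$ in the $L^2$-closure of $X(E)$, and let $S:=S_{\R^3}=-\Delta+V$. We extend $e^{-tS_E}$ by zero on the orthogonal complement of that closure. If $E$ is a smooth bounded domain, $S_E$ is the Dirichlet realization of $S$. Kato's version of the Trotter formula \cite{K} states that
\begin{equation}\label{trotter}
e^{-tS_E}f=\lim_{n\to\infty}\big(\chi_E\,e^{-tS/n}\big)^nf\quad\text{in }L^2,\qquad f\in L^2(\R^3),\ t>0.
\end{equation}

Let $\K\subset L^2(\R^3)$ be the closed convex cone of the functions $\gamma g$, where $g=g(r,z)\ge0$ is nonincreasing in $r$.

\begin{lemma}\label{cone}
If $E=E^\sharp$, then $e^{-tS_E}\K\subset\K$. If in addition $E$ is a smooth bounded domain, the positive first eigenfunction $u$ of $S_E$ satisfies $u_r+bru\le0$.
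\end{lemma}
\begin{proof}
By Mehler's formula, $e^{-tS}(\gamma g)=e^{-2bt}\gamma\,(G_t*g)(e^{-2bt}x',z)$, where $G_t$ is the product of a radial Gaussian in $x'$ and a Gaussian in $z$. A convolution of radially nonincreasing functions is radially nonincreasing, so $e^{-tS}$ preserves $\K$. Multiplication by $\chi_E$ does too, and \eqref{trotter} gives the first statement. For the second, $u$ is a positive multiple of $\lim_{t\to\infty}e^{t\mu(E)}e^{-tS_E}(\gamma\chi_E)$.
\end{proof}

We identify symmetric functions with functions of $p=(r,z)$ in the quadrant $\Pi:=[0,\infty[^2$, which we order by
$$
(r,z)\preceq(\tilde r,\tilde z)\quad\Longleftrightarrow\quad r\le\tilde r\ \text{ and }\ z\ge\tilde z.
$$
The corresponding lattice operations are denoted by $\wedge$ and $\vee$. A function is called \emph{$\preceq$-increasing} if it is nondecreasing for this order.

\begin{definition}
A smooth bounded symmetric domain $\Omega$ is \emph{monotone} if $\chi_\Omega$ is nonincreasing in $r$ and in $|z|$.
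\end{definition}

For such a domain we write $\Sigma:=\Omega\cap\{z=0\}$ and $\omega:=\{(r,z);\ r,z>0,\ (r,0,z)\in\Omega\}$. The set $\omega$ is a Jordan domain, bounded by a segment of the axis, a radius of the disk $\Sigma$, and a meridian arc $\Gamma$ of $\partial\Omega$. The arc $\Gamma$ is totally ordered by $\preceq$, from the pole to the equator.

\begin{lemma}\label{TP}
Let $\Omega$ be a monotone domain and let $u$ be the positive first eigenfunction of $S_\Omega$. Then:
\begin{itemize}
\item[(i)] $\kappa(r):=-u_{zz}(r,0)/u(r,0)$ is nondecreasing;
\item[(ii)] if $F\ge0$ is bounded, symmetric and $\preceq$-increasing in $\Omega$, then so is $u^{-1}e^{-tS_\Omega}(Fu)$ for all $t>0$.
\end{itemize}
\end{lemma}
\begin{proof}
For $f,g\ge0$ on $\Pi$ we write $f\trianglelefteq g$ if
$$
f(p)\,g(\tilde p)\le f(p\wedge\tilde p)\,g(p\vee\tilde p)\qquad\forall p,\tilde p\in\Pi.
$$
We use the four functions theorem (\cite{AD}, \cite[Theorem 2.1]{KR}): if nonnegative functions satisfy $f_1(y)f_2(\tilde y)\le f_3(y\wedge\tilde y)f_4(y\vee\tilde y)$ for all $y,\tilde y\in\Pi$, then $\int f_1\int f_2\le\int f_3\int f_4$.

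\medskip\noindent\textbf{Claim:} if $f,g\in L^2(\R^3)$ are symmetric and $f\trianglelefteq g$, then $e^{-tS_\Omega}f\trianglelefteq e^{-tS_\Omega}g$.

\medskip
On symmetric functions $e^{-tS}$ is an integral operator on $\Pi$, with a kernel $K(p,y)$, $p=(r,z)$, $y=(s,\zeta)$. Up to nonnegative factors that depend on only one of the four variables, $K$ equals $I_0(ars)\cosh(z\zeta/2t)$, where $a>0$ and $I_0$ is the modified Bessel function. Both $I_0$ and $\cosh$ are power series with nonnegative coefficients, so $\log I_0(e^\xi)$ and $\log\cosh(e^\xi)$ are convex in $\xi$. It follows that
$$
K(p,y)K(\tilde p,\tilde y)\le K(p\wedge\tilde p,y\wedge\tilde y)\,K(p\vee\tilde p,y\vee\tilde y).
$$
Applying the four functions theorem to $K(p,\cdot)f$, $K(\tilde p,\cdot)g$, $K(p\wedge\tilde p,\cdot)f$ and $K(p\vee\tilde p,\cdot)g$, we see that $e^{-tS}$ preserves $\trianglelefteq$.

Next, if $p$ and $\tilde p$ are not comparable, say $r<\tilde r$ and $z<\tilde z$, then $p\wedge\tilde p=(r,\tilde z)$ and $p\vee\tilde p=(\tilde r,z)$. Both points lie in $\Omega$ when $\tilde p$ does. Hence $\chi_\Omega\trianglelefteq\chi_\Omega$, and multiplication by $\chi_\Omega$ preserves $\trianglelefteq$. By \eqref{trotter} the desired inequality holds for a.e. pair $(p,\tilde p)$, and by continuity for all pairs. This proves the claim.

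\medskip
Taking $f=g=\chi_\Omega$ and letting $t\to\infty$, we get $u\trianglelefteq u$. In particular $u(r,z)/u(r,0)$ is nonincreasing in $r$, and (i) follows by expanding at $z=0$. If $F$ is as in (ii), then $u\trianglelefteq Fu$, and the claim gives $u\trianglelefteq e^{-tS_\Omega}(Fu)$. For $\tilde p\preceq p$ this inequality is (ii).
\end{proof}

\section{Symmetrization of the magnetic eigenvalue}\label{S:symm}

In this section we bound $\lambda_1(\Omega,B)$ from below by $\mu(\Omega^\sharp)$. The inequality in the next lemma is that of \cite{E1}, in the form of \cite[Lemma 2.1]{WZ}. We include a proof because we also need the case of equality.

\begin{lemma}\label{planar}
Let $f\in L^2(\R^2;\mathbb C)$ with $\nabla_Af\in L^2$ and $|\{f\ne0\}|<\infty$, and let $q$ be the symmetric decreasing rearrangement of $|f|$. Then
$$
\int_{\R^2}|\nabla_Af|^2\,dx'\ge\int_{\R^2}\big(Bq^2+(q_r+brq)_-^2\big)\,dx'.
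$$
If equality holds, $q$ is Lipschitz and $q_r+brq<0$ a.e. in $\{q>0\}$, then $|f|$ is a translate of $q$.
\end{lemma}
\begin{proof}
Write $\rho:=|f|$, $\nabla_Af=(D_1f,D_2f)$ and $j:=\operatorname{Im}(\overline{D_1f}\,D_2f)$. In $\{\rho>0\}$ the field $Y:=\operatorname{Im}(\bar f\,\nabla_Af)/\rho$ satisfies
\begin{equation}\label{pointwise}
|\nabla_Af|^2=|\nabla\rho|^2+|Y|^2,\qquad j=\rho_{x_1}Y_2-\rho_{x_2}Y_1,
\end{equation}
while $\nabla_Af=0$ a.e. in $\{\rho=0\}$. For a bounded Borel function $k$ let $h(t):=\int_0^tsk(s)\,ds$. Then
\begin{equation}\label{flux}
\int k(\rho)\,j\,dx'=-B\int h(\rho)\,dx'.
\end{equation}
Indeed, if $f\in C_c^\infty$ and $k\in C_c(]0,\infty[)$, then $\operatorname{curl}(Y/\rho)=B$ in $\{\rho>0\}$. Hence the compactly supported field $h(\rho)Y/\rho$ has curl $k(\rho)j+Bh(\rho)$, which gives \eqref{flux}. The identity extends to all $f$ by density. It then extends to all $k$, because both sides are integrals of $k$ against finite measures on $]0,\infty[$.

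Assume now $0\le k\le1$ and let $G(t):=\int_0^t\sqrt{1-k^2}\,ds$. By \eqref{pointwise}, $|Y|^2\ge-2k(\rho)j-k(\rho)^2|\nabla\rho|^2$. Using \eqref{flux}, the P\'olya--Szeg\H o inequality and an integration by parts, we obtain
\begin{align*}
\int|\nabla_Af|^2&\ge\int|\nabla G(\rho)|^2+2B\int h(\rho)\ge\int|\nabla G(q)|^2+2B\int h(q)\\
&=\int\big((1-k(q)^2)\,q_r^2+2b\,k(q)\,rq|q_r|\big).
\end{align*}
A value taken by $q$ at a radius where $q_r<0$ is taken only there. So we can choose $k$ with $k(q)|q_r|=\min\{|q_r|,brq\}$ a.e. The last integrand is then $2brq|q_r|+(q_r+brq)_-^2$, and $\int2brq|q_r|=B\int q^2$. This proves the inequality.

Under the additional assumptions, $k<1$ a.e. in $[0,\max q]$. Thus $G$ is strictly increasing there, and $\nabla G(q)\neq0$ a.e. in $\{q>0\}$. Since equality holds in the P\'olya--Szeg\H o inequality, the theorem of Brothers and Ziemer \cite{BZ,BF} shows that $G(\rho)$ is a translate of $G(q)$. Hence $\rho$ is a translate of $q$.
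\end{proof}

Let $\psi\in L^2(\R^3;\mathbb C)$ with $\nabla_A\psi\in L^2$ and $|\{\psi\neq0\}|<\infty$, and let $q:=|\psi|^\sharp$. Then $|\psi|$ and $q$ belong to $H^1$, and $\|q_z\|_{L^2}\le\||\psi|_z\|_{L^2}\le\|\psi_z\|_{L^2}$ (see \cite[Chap.~6]{Bae}). Applying Lemma \ref{planar} on each slice we get
\begin{equation}\label{slices}
\int\big(|\nabla_A\psi|^2-B|\psi|^2\big)\,dx\ge\int\big((q_r+brq)_-^2+q_z^2\big)\,dx.
\end{equation}
Only the negative part of $q_r+brq$ appears here. We compensate for this with an identity of Picone type. If $v=v(r,z)>0$, and
$$
\alpha:=q_r+brq,\qquad\beta:=-\frac qv\,(v_r+brv),
$$
then from $\nabla_\gamma(q^2/v)=2(q/v)\nabla_\gamma q-(q/v)^2\nabla_\gamma v$ we find
\begin{equation}\label{picone}
\alpha_-^2+q_z^2-\nabla_\gamma v\cdot\nabla_\gamma\frac{q^2}v=(\alpha_--\beta)^2+2\alpha_+\beta+\Big(q_z-\frac qvv_z\Big)^2.
\end{equation}
The right-hand side is nonnegative whenever $v_r+brv\le0$.

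\begin{proposition}\label{reduction}
For every nonempty open set $\Omega$ of finite measure, $\lambda_1(\Omega,B)\ge\mu(\Omega^\sharp)$.
\end{proposition}
\begin{proof}
Let $E:=\Omega^\sharp$ and $\ell<\mu(E)$. By Lemma \ref{cone}, $v_0:=\int_0^\infty e^{\ell t}e^{-tS_E}(\gamma\chi_E)\,dt$ belongs to $\K$. It also belongs to $X(E)$, and by \eqref{energy} it satisfies
$$
\int\nabla_\gamma v_0\cdot\nabla_\gamma w=\int\big((\ell-B)v_0+\gamma\big)w\qquad\forall w\in X(E).
$$
Let $v:=v_0+\eps\gamma$, where $\eps>0$ and $(\ell-B)\eps\le1$. Then $\nabla_\gamma v=\nabla_\gamma v_0$ and $(\ell-B)v_0+\gamma\ge(\ell-B)v$. If $\psi\in C_c^\infty(\Omega;\mathbb C)$, then $q=|\psi|^\sharp$ is bounded, has compact support and vanishes outside $E$. So $w=q^2/v$ is admissible, and \eqref{slices}, \eqref{picone} give
$$
\int\big(|\nabla_A\psi|^2-B|\psi|^2\big)\ge(\ell-B)\int q^2=(\ell-B)\int|\psi|^2.
$$
We conclude by letting $\ell\to\mu(E)$.
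\end{proof}

\section{Existence and regularity of minimizers for the reduced problem}\label{S:exist}

In view of Proposition \ref{reduction}, in this section we study
$$
\Oc:=\inf\{\E(w);\ w\in X,\ \|w\|_{L^2}=1,\ |\{w\ne0\}|\le c\}.
$$
Let $J(w):=\E(w)-\Oc\int w^2$. By a \emph{minimizer} we mean a nonnegative $u\in X\setminus\{0\}$ with $J(u)=0$ and $|\{u>0\}|\le c$. The following lemma is the counterpart of \cite[Lemma 5.1]{CIP}.

\begin{lemma}\label{stretch}
If $w\in X$ and $0<m:=|\{w\ne0\}|<\infty$, then
$$
J(w)\ge\Big(1-\frac{m^2}{c^2}\Big)\int w_z^2\,dx.
$$
In particular $|\{u>0\}|=c$ for every minimizer $u$.
\end{lemma}
\begin{proof}
The function $\tilde w(x',z):=w(x',mz/c)$ satisfies $|\{\tilde w\neq0\}|=c$. Therefore
$0\le\frac mcJ(\tilde w)=J(w)+\big(\frac{m^2}{c^2}-1\big)\int w_z^2$.
\end{proof}

\begin{proposition}\label{exist}
Minimizers exist. For every minimizer $u$, the set $\Omega:=\{u>0\}$ is a bounded domain with analytic boundary, on which $|\nabla u|$ is a positive constant. After a vertical translation, $u$ is symmetric.
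\end{proposition}
\begin{proof}
The argument has four steps.

\step{1} existence.

Let $(w_n)$ be a nonnegative minimizing sequence. Steiner symmetrization in $z$ does not increase $\E$, so we may assume that $w_n$ is nonincreasing in $|z|$. The slice of $\{w_n>0\}$ at height $z$ then has area at most $c/(2|z|)$, and the planar Faber--Krahn inequality gives $\int_{\{|z|>T\}}w_n^2\le C/T$. The potential gives $\int_{\{r>T\}}w_n^2\le C/T^2$. Hence a subsequence converges weakly in $X$, strongly in $L^2$ and a.e. By lower semicontinuity and Fatou's lemma, the limit is a minimizer.

\step{2} every minimizer $u$ has bounded support.

As in \cite{Bu,CIP}, the point is that removing volume has a definite cost. Since $J\ge0$ on $X(\Omega)$ and $J(u)=0$, the bilinear form of $J$ vanishes at $(u,\eta^2u)$ for every bounded Lipschitz function $\eta$. This means that
\begin{equation}\label{ims}
J(\eta u)=\int u^2|\nabla\eta|^2\,dx.
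\end{equation}
Put $M(T):=\int_{\{|x|>T\}}u^2$ and $v(T):=|\Omega\cap\{|x|>T\}|$, and fix $T_0$ with $a:=\int_{\{|x|<T_0\}}u_z^2>0$. Let $T\ge T_0$ and $0<\delta\le1$. First take $\eta=1$ for $|x|\le T$, $\eta=0$ for $|x|\ge T+\delta$, and $|\nabla\eta|\le1/\delta$. Lemma \ref{stretch} and \eqref{ims} give
$$
\frac ac\,v(T+\delta)\le\delta^{-2}M(T).
$$
Then take $0\le\eta\le1$ with $\eta=0$ for $|x|\le T+\delta$, $\eta=1$ for $|x|\ge T+2\delta$, and $|\nabla\eta|\le1/\delta$. The H\"older and Sobolev inequalities and \eqref{ims} give
$$
M(T+2\delta)\le Cv(T+\delta)^{2/3}\int|\nabla(\eta u)|^2\le C\delta^{-10/3}M(T)^{5/3}.
$$
Since $M(T)\to0$ as $T\to\infty$, De Giorgi's iteration with $\delta=2^{-n}$ shows that $M(T)=0$ for large $T$.

\step{3} regularity and connectedness.

We use the following result of Russ, Trey and Velichkov \cite[Theorem 1.5 and Sect.~5]{RTV}. Let $D\subset\R^3$ be a ball with $|D|>c$ and let $\Phi$ be Lipschitz in $D$. Suppose that $\Omega$ minimizes
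$$
\min_{g\in H^1_0(\Omega)\setminus\{0\}}\frac{\int e^{-\Phi}|\nabla g|^2}{\int e^{-\Phi}g^2}
$$
among the quasi-open subsets of $D$ of measure at most $c$. Then $\Omega$ is open, $\partial\Omega\cap D$ is of class $C^{1,\alpha}$, and there the eigenfunction satisfies $|\nabla g|^2=\Lambda e^\Phi$ for a constant $\Lambda>0$.

By \eqref{energy} and Step 2, this applies with $\Phi=br^2$, $g=u/\gamma$ and a ball $D\supset\overline\Omega$. So $|\nabla u|^2=\Lambda$ on $\partial\Omega$, and $\partial\Omega$ is analytic by the hodograph method of \cite{KN}. The restriction of $u$ to a component of $\Omega$ is again a minimizer. By Lemma \ref{stretch} that component has volume $c$, so $\Omega$ is connected.

\step{4} symmetry.

The map $u\mapsto u^\sharp$ does not increase $\int|\nabla u|^2$. Since $V$ is strictly increasing in $r$, it strictly decreases $\int Vu^2$ unless $u=u^\sharp$. Hence $u=u^\sharp$.

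For the variable $z$ we use the reflection method of \cite{Lo}. Translate $u$ so that $\{z=0\}$ bisects the volume of $\Omega$, and let $u^\pm(x',z):=u(x',\pm|z|)$. Both functions satisfy the volume constraint, and $J(u^+)+J(u^-)=0$. So $u^+$ is a minimizer. By Step 3, $u$ and $u^+$ are continuous, and analytic in their connected positivity sets. They agree in $\Omega\cap\{z>0\}$, and therefore everywhere.
\end{proof}

The dilation $x\mapsto\sqrt{\Oc}\,x$ turns our problem into one of the same kind, with $b$ replaced by $b/\Oc$ and with optimal value $1$.

\begin{proposition}\label{stable}
Assume $\Oc=1$ and let $u$ be a symmetric minimizer, normalized by $|\nabla u|=1$ on $\partial\Omega$. Then $(\Omega,u)$ is a stable solution of \eqref{over}.
\end{proposition}
\begin{proof}
Only the inequality $\sigma_2\ge0$ remains to be shown. Let $L:=-\Delta+V-1$. For any solution of \eqref{over} we have $\nabla u=-\nu$ and $\Delta u=0$ on $\partial\Omega$. Hence, for tangent vectors $\tau$,
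\begin{equation}\label{hess}
\nabla^2u\,\tau=-\partial_\tau\nu,\qquad\nabla^2u\,\nu=H\nu\qquad\text{on }\partial\Omega.
\end{equation}
We compute the second variation as in \cite{CJK}. Extend $u$ and a given $\phi\in C^\infty(\overline\Omega)$ smoothly to a small neighborhood of $\overline\Omega$, so that $u<0$ outside $\overline\Omega$. For small $|t|$ let
$$
w_t:=u+t\phi,\qquad\Omega_t:=\{w_t>0\},\qquad m(t):=|\Omega_t|,\qquad I(t):=J((w_t)_+)+m(t).
$$
The normal velocity of $\partial\Omega_t$ is $\phi/|\nabla w_t|$. By \eqref{hess}, $|\nabla w_t|^2=1-2t(\partial_\nu\phi+H\phi)+O(t^2)$ on $\partial\Omega_t$. Thus
$$
I'(t)=2\int_{\Omega_t}\phi\,Lw_t\,dx+\int_{\partial\Omega_t}\phi\,\frac{1-|\nabla w_t|^2}{|\nabla w_t|}\,d\sigma=2t\,Q(\phi)+O(t^2),
$$
and $m(t)=c+t\int_{\partial\Omega}\phi\,d\sigma+O(t^2)$. Since $I(0)=c$, Lemma \ref{stretch} for $(w_t)_+$ reads
$$
t^2Q(\phi)+o(t^2)\ge(c-m(t))\Big(\frac2c\int u_z^2\,dx-1+o(1)\Big).
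$$
With $\phi=1$ and both signs of $t$, this gives $2\int u_z^2=c$. If now $\int_{\partial\Omega}\phi\,d\sigma=0$, the right-hand side is $o(t^2)$, so $Q(\phi)\ge0$. By density $Q\ge0$ on a hyperplane of $H^1(\Omega)$, whence $\sigma_2\ge0$.
\end{proof}

\section{Nondegeneracy of stable solutions of the overdetermined problem}\label{S:nondeg}

In this section $(\Omega,u)$ is any stable solution of \eqref{over}. We set
$$
L:=-\Delta+V-1,\qquad\Rb\phi:=\partial_\nu\phi+H\phi,
$$
and call $\phi$ a \emph{Jacobi field} if $L\phi=0$ in $\Omega$ and $\Rb\phi=0$ on $\partial\Omega$. Jacobi fields form the kernel of $Q$. They are smooth in $\overline\Omega$ and analytic in $\Omega$.

Let $u_d:=u-x\cdot\nabla u$ and $\xi:=x_1u_z-zu_{x_1}$. Differentiating the equation and using \eqref{hess}, we find
\begin{equation}\label{table}
\begin{gathered}
Lu_z=0,\qquad Lu_{x_1}=-2b^2x_1u,\qquad L\xi=2b^2x_1z\,u,\qquad Lu_d=(4V-2)u,\\
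\Rb u_z=\Rb u_{x_1}=\Rb\xi=\Rb u_d=0,\qquad\Rb u=-1.
\end{gathered}
\end{equation}
Since $u_d=x\cdot\nu$ on $\partial\Omega$, Green's formula for $u$ and $u_d$ gives
\begin{equation}\label{poho}
\int_\Omega(1-2V)u^2\,dx=\frac32|\Omega|.
\end{equation}

\begin{lemma}\label{mono}
Let $b>0$. Then:
\begin{itemize}
\item[(i)] $u_z<0$ in $\Omega\cap\{z>0\}$, $u_{zz}<0$ on $\Omega\cap\{z=0\}$, and every Jacobi field which is odd in $z$ is a multiple of $u_z$;
\item[(ii)] every Jacobi field is axially symmetric;
\item[(iii)] $\Omega$ is a monotone domain, and $|x|$ decreases strictly along $\Gamma$ from the pole to the equator.
\end{itemize}
\end{lemma}
\begin{proof}
The first eigenfunction of $Q$ is simple and positive, hence symmetric. As $\sigma_2\ge0$, we have $Q(\phi)\ge0$ whenever $\phi$ is odd in $z$ or in $x_1$, with equality only for Jacobi fields.

(i) If a Jacobi field $\phi$ is odd in $z$, then $\operatorname{sgn}(z)|\phi|$ is a Jacobi field as well. By the strong maximum principle, $\phi$ either vanishes identically or has no zero in the connected set $\Omega\cap\{z>0\}$. So these fields form a line, spanned by $u_z$. The sign of $u_z$ is read at a highest point of $\overline\Omega$, and Hopf's lemma gives the sign of $u_{zz}$.

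(ii) If a Jacobi field $\phi$ is odd in $x_1$, then $\operatorname{sgn}(x_1)|\phi|$ is a Jacobi field. Green's formula with $u_{x_1}$ gives $\int|x_1|u|\phi|=0$, so $\phi=0$. Thus every Jacobi field is even with respect to every plane containing the axis.

(iii) Let either $w=-u_{x_1}$ and $G=\Omega\cap\{x_1>0\}$, or $w=\xi$ and $G=\Omega\cap\{x_1>0,z>0\}$. Then $Lw>0$ in $G$, $\Rb w=0$, and $w=0$ on $\Omega\cap\partial G$. Odd reflection in $x_1$ shows that $0\le Q(w_-\chi_G)=-\int_Gw_-Lw$. Hence $w\ge0$ in $G$.

The first choice gives $u_r\le0$, so by (i) the domain is monotone. For the second, Hopf's lemma and $\Rb\xi=0$ give $\xi>0$ on $\partial\Omega\cap\{x_1>0,z>0\}$. On $\Gamma$ we have $\xi=z\nu_r-r\nu_z=-\frac12\frac d{ds}|x|^2$, where $s$ is the arc length from the pole.
\end{proof}

The next result is the core of the paper.

\begin{proposition}\label{nondeg}
A stable solution has no nonzero symmetric Jacobi field.
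\end{proposition}
\begin{proof}
If $b=0$, then $\Omega$ is the ball of radius $\pi$ by Serrin's theorem \cite{S}, and we expand in spherical harmonics. A radial solution of $L\phi=0$ is a multiple of $u$, and $\Rb u\ne0$. In degree one the lowest eigenvalue of $Q$ is $0$, because the radial derivative of $u$ has a sign. Hence $Q$ is positive definite in higher degrees. Harmonics of degree one are not symmetric, so the statement holds.

Let $b>0$, and suppose that $\phi\ne0$ is a symmetric Jacobi field. We apply Green's formula to $\phi$ and $u$ in $\Omega$, to $\phi$ and $u_d$ in $\Omega$, and to $\phi$ and $u_z$ in $\Omega\cap\{z>0\}$. By \eqref{table} we obtain
\begin{equation}\label{three}
\int_{\partial\Omega}\phi\,d\sigma=0,\qquad\int_\Omega(1-2V)u\phi\,dx=0,\qquad\int_\Sigma u_{zz}\phi\,dx'=0.
\end{equation}
The function $\phi$ does not vanish identically on $\partial\Omega$, since otherwise it would be a multiple of $u$. So it takes both signs on $\Gamma$.

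\step{1} after replacing $\phi$ by $-\phi$ if necessary, there is $p_0\in\Gamma$ such that $\phi(p)\le0$ for $p\in\Gamma$, $p\preceq p_0$, and $\phi(p)\ge0$ for $p\in\Gamma$, $p\succeq p_0$.

\medskip
We first check, by Courant's argument, that $\omega\cap\{\phi>0\}$ and $\omega\cap\{\phi<0\}$ are connected. Suppose that one of them has two components $D_1$, $D_2$. Let $\phi_i\in H^1(\Omega)$ be the symmetric function equal to $\phi$ in $D_i$ and to $0$ in $\omega\setminus D_i$. Then $Q$ vanishes on the span of $\phi_1$ and $\phi_2$. A nonzero element of this span is orthogonal to the first eigenfunction, and is therefore a Jacobi field. It vanishes in the open set where $\phi$ has the other sign, which contradicts analyticity.

If the assertion were false, there would be points $p_1\prec p_2\prec p_3$ in the interior of $\Gamma$ at which $\phi$ has alternating signs, say $\phi(p_1),\phi(p_3)>0>\phi(p_2)$. Join $p_1$ to $p_3$ by a simple arc in $\omega\cap\{\phi>0\}$. This arc separates $p_2$ from $\{z=0\}$ in $\overline\omega$, and the connected set $\omega\cap\{\phi<0\}$ lies on the side of $p_2$. Hence $\phi\ge0$ on $\Sigma$. By Lemma \ref{mono}(i) and the last identity in \eqref{three}, $\phi=0$ on $\Sigma$. Since also $\phi_z=0$ on $\Sigma$, uniqueness for the Cauchy problem gives $\phi=0$, a contradiction.

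\step{2} let $\Theta:=\int_\Omega u\phi\,dx\big/\int_\Omega u^2\,dx$. For every bounded, symmetric, $\preceq$-increasing $F\ge0$,
\begin{equation}\label{corr}
\int_\Omega Fu\phi\,dx\ge\Theta\int_\Omega Fu^2\,dx,
\end{equation}
and the inequality is strict for $F=V$.

\medskip
For $t>0$ let $w_t:=e^te^{-tS_\Omega}(Fu)$. This function is smooth in $\overline\Omega$, vanishes on $\partial\Omega$ and solves $\partial_tw_t=-Lw_t$. The quotient $F_t:=w_t/u$ extends continuously to $\overline\Omega$, with $F_t=-\partial_\nu w_t$ on $\partial\Omega$. By Lemma \ref{TP}(ii), $F_t$ is nondecreasing along $\Gamma$. Using $L\phi=0$, the first identity in \eqref{three} and Step 1, we get
$$
\frac d{dt}\int_\Omega\phi w_t\,dx=\int_{\partial\Omega}\phi\,\partial_\nu w_t\,d\sigma=-\int_{\partial\Omega}\phi\,\big(F_t-F_t(p_0)\big)\,d\sigma\le0.
$$
In $L^2(\Omega)$ we have $w_t\to Fu$ as $t\to0$, and $w_t\to u\int Fu^2/\int u^2$ as $t\to\infty$. This proves \eqref{corr}.

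If $F=V$, then $Fu$ lies in the domain of $S_\Omega$, so the formula for the derivative also holds at $t=0$. Along the analytic arc $\Gamma$ the function $V$ is nondecreasing and not constant, hence strictly increasing. The derivative at $t=0$ is therefore negative, and \eqref{corr} is strict.

\step{3} conclusion.

\medskip
The second identity in \eqref{three}, Step 2 with $F=V$, and \eqref{poho} give
$$
0=\int_\Omega(1-2V)u\phi\,dx<\Theta\int_\Omega(1-2V)u^2\,dx=\frac32\,\Theta\,|\Omega|.
$$
Hence $\Theta>0$. On the other hand, $\kappa=-u_{zz}/u$ is positive and nondecreasing in $r$ on $\Sigma$, by Lemmas \ref{mono}(i) and \ref{TP}(i). So we may take $F=\frac1{2\eps}\min\{\kappa(r),n\}\chi_{\{|z|<\eps\}}$ in \eqref{corr}. Letting $\eps\to0$ and then $n\to\infty$, we find
$$
-\int_\Sigma u_{zz}\phi\,dx'=\int_\Sigma\kappa u\phi\,dx'\ge\Theta\int_\Sigma\kappa u^2\,dx'>0.
$$
This contradicts the last identity in \eqref{three}.
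\end{proof}

\begin{corollary}\label{spectrum}
If $b>0$, every stable solution satisfies $\sigma_1<\sigma_2=0<\sigma_3$.
\end{corollary}
\begin{proof}
By Lemma \ref{mono} and Proposition \ref{nondeg}, the kernel of $Q$ is spanned by $u_z$. This function changes sign, so $\sigma_1<0$.
\end{proof}

\section{Uniqueness and convexity of the optimal domain}\label{S:unique}

In this section we continue stable solutions down to $b=0$. Domains are compared by writing one boundary as a normal graph over the other. For solutions of \eqref{over}, uniform $C^{1,\alpha}$ bounds on the boundaries imply uniform $C^k$ bounds for every $k$, by the hodograph transform and Schauder estimates \cite{KN}. So the choice of the norm will not matter.

\begin{lemma}\label{local}
Let $\Omega$ be a stable solution for $b=b_0\ge0$. For $b\geq0$ near $b_0$ there is exactly one symmetric solution $(\Omega_b,u_b)$ in a fixed $C^{2,\alpha}$ neighborhood of $\Omega$. It depends on $b$ in a $C^1$ way, and
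\begin{equation}\label{vol}
\frac d{db}|\Omega_b|=2b\int_{\Omega_b}r^2u_b^2\,dx.
\end{equation}
If $b_0>0$, these solutions are stable.
\end{lemma}
\begin{proof}
For a small symmetric $h\in C^{2,\alpha}(\partial\Omega)$, consider the domain bounded by $\{x+h(x)\nu(x)\}$. Let $\mu$ be the first eigenvalue of $-\Delta+b^2r^2$ in this domain, and let $w$ be the positive eigenfunction with $\frac12\int w^2=s$. The map
$$
\Psi(h,s,b):=\big(|\nabla w|\circ(\mathrm{id}+h\nu)-1,\ \mu-1\big)\in C^{1,\alpha}_{\rm sym}(\partial\Omega)\times\R
$$
is of class $C^1$ (see \cite[Chap.~5]{HP}), and its zeros are the symmetric solutions near $\Omega$. By \eqref{hess}, its differential in $(h,s)$ at the given solution is $(\dot h,\dot s)\mapsto(-\Rb\phi,\ell)$, where the shape derivatives $\phi$ of $w$ and $\ell$ of $\mu$ are determined by
$$
L\phi=\ell u\ \text{ in }\Omega,\qquad\phi=\dot h\ \text{ on }\partial\Omega,\qquad\int_\Omega u\phi\,dx=\dot s.
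$$
By Proposition \ref{nondeg} and the Fredholm alternative, the problem $L\phi=\ell u$, $\Rb\phi=g$ has exactly one symmetric solution $\phi\in C^{2,\alpha}(\overline\Omega)$ for each $(g,\ell)\in C^{1,\alpha}_{\rm sym}(\partial\Omega)\times\R$. So the differential is invertible, and the implicit function theorem applies.

Since $|\nabla u_b|=1$ on $\partial\Omega_b$, Hadamard's formula applied to the identity $\mu=1$ gives \eqref{vol}. If $b_0>0$, the inequalities $\sigma_1<0<\sigma_3$ of Corollary \ref{spectrum} persist near $b_0$. The number $0$ is always an eigenvalue, with eigenfunction $\partial_zu_b$, and so $\sigma_2=0$.
\end{proof}

\begin{lemma}\label{compact}
Let $(\Omega_n,u_n)$ be stable solutions with parameters $b_n>0$. Assume that $b_n\to\bar b<\frac12$ and $|\Omega_n|\le c$. Then a subsequence converges smoothly to a stable solution with parameter $\bar b$.
\end{lemma}
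\begin{proof}
In the first three steps we omit the index $n$. All constants are independent of it.

\step{1} $u$, $|\nabla u|$ and $u|\nabla V|$ are bounded.

By Lemmas \ref{mono} and \ref{cone}, $u_r+bru\le0$. Multiplying by $ru$ and integrating, we get $\int Vu^2\le b\int u^2$. Then \eqref{poho} gives
\begin{equation}\label{L2}
(1-2b)\int u^2\,dx\le\frac32|\Omega|\le\int u^2\,dx.
\end{equation}
Extended by zero, $u$ satisfies $-\Delta u\le u$ in $\R^3$. The local maximum principle \cite[Theorem 8.17]{GT} gives $u\le M$ for a constant $M$. Since $u/\gamma$ is nonincreasing in $r$, we have $u\le M\gamma$, and so $u|\nabla V|\le C$.

For a unit vector $e$, the function $w:=(\partial_eu-1)_+$ vanishes on $\partial\Omega$. Extended by zero, it satisfies $-\Delta w\le w+C$ in $\R^3$, and $\|w\|_{L^2}\le\|\nabla u\|_{L^2}\le\|u\|_{L^2}$. The same theorem gives $w\le C$.

\step{2} $H$ is bounded from above.

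By Step 1, $P:=|\nabla u|^2$ satisfies
$$
\Delta P\ge2(V-1)P+2u\nabla V\cdot\nabla u\ge VP-C_0
$$
for some $C_0>0$. The function $W:=1+C_0(2Mu-u^2)\ge1$ satisfies $\Delta W\le VW-2C_0P$. So $\Delta(P-W)\ge C_0>0$ wherever $P>W$. As $P=W$ on $\partial\Omega$, it follows that $P\le W$ in $\Omega$. Hence $-2H=\partial_\nu P\ge\partial_\nu W=-2C_0M$, that is, $H\le C_1:=C_0M$.

\step{3} the domains are uniformly bounded and uniformly star-shaped.

Parametrize $\Gamma$ by arc length from the pole, and write $(\nu_r,\nu_z)=(\sin\theta,\cos\theta)$. Then $\theta\in[0,\frac\pi2]$, with $\theta=0$ at the pole and $\theta=\frac\pi2$ at the equator, and
$$
r'=\cos\theta,\qquad z'=-\sin\theta,\qquad H=\theta'+\frac{\sin\theta}r.
$$
Let $\delta:=1/(2C_1)$. From $(r\sin\theta)'=Hrr'$ we get $\sin\theta\le C_1r/2$, so $\theta<\frac\pi4$ where $r\le\delta$. From $\theta'\le C_1$ we get $\theta>\frac\pi4$ at arc distance less than $\pi/(4C_1)$ from the equator. As $\pi/(4\sqrt2\,C_1)>\delta$, this gives $\theta>\frac\pi4$ where $z\le\delta$. Consequently
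$$
x\cdot\nu=r\sin\theta+z\cos\theta\ge\delta/\sqrt2\qquad\text{on }\partial\Omega.
$$
By monotonicity $2\pi r^2z\le c$ on $\Gamma$, which bounds the part of $\Gamma$ where $r,z\ge\delta$. Each of the two remaining parts has length at most $\sqrt2\,\delta$. So $\Omega$ lies in a fixed ball.

\step{4} passage to the limit.

By Step 3, the surfaces $\partial\Omega_n$ are radial graphs of uniformly Lipschitz functions, bounded from above and away from zero. Along a subsequence these functions converge uniformly and define a Lipschitz domain $\Omega$, and $u_n\to u$ uniformly in $\R^3$. By \eqref{L2}, $u\not\equiv0$. Since $u$ solves the equation in $\Omega$, we have $\Omega=\{u>0\}$. Viscosity solutions are preserved under uniform convergence of the functions and Hausdorff convergence of their supports. Thus $|\nabla u|=1$ on $\partial\Omega$ in the sense of \cite[Definition 2.2]{DS}.

We now use two theorems of De Silva for the one-phase problem with a bounded continuous right-hand side. By \cite[Theorem 1.2]{DS}, Lipschitz free boundaries are $C^{1,\alpha}$. So $u$ is as flat as we wish near every point of $\partial\Omega$, at a small fixed scale, and the same holds for $u_n$ when $n$ is large. By \cite[Theorem 1.1]{DS}, flat free boundaries are $C^{1,\alpha}$, with universal estimates. The convergence is therefore smooth, and $\sigma_2\ge0$ passes to the limit.
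\end{proof}

\begin{proposition}\label{branch}
If there is a stable solution for some $b_0>0$, then $b_0<\frac12$ and there is exactly one stable solution $\Omega_b$ for each $b\in[0,b_0]$. These solutions form a $C^1$ curve.
\end{proposition}
\begin{proof}
By \eqref{energy}, $(1-2b_0)\int u^2=\int|\nabla_\gamma u|^2>0$, so $b_0<\frac12$. By Lemma \ref{local}, the given solution lies on a curve of stable solutions defined on a maximal interval $]b_1,b_0]$, with $b_1\ge0$. By \eqref{vol} the volumes are bounded along this curve. So Lemma \ref{compact} gives a sequence $b_n\downarrow b_1$ such that $\Omega_{b_n}$ converges to a stable solution with parameter $b_1$.

The local curve through this limit meets our curve at $b_n$ for large $n$. By local uniqueness the two curves agree on the whole interval where both are defined. Thus our curve extends to $b_1$. If $b_1>0$ it extends further, against maximality. Hence $b_1=0$.

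Every stable solution therefore lies on a curve of stable solutions that reaches $b=0$, where the only one is the ball of radius $\pi$ \cite{S}. The set of parameters at which two such curves agree contains $0$, is closed, and is open by Lemma \ref{local}. So they coincide.
\end{proof}

For convexity we need the following observation.

\begin{lemma}\label{strict}
If a solution $\Omega$ of \eqref{over} is convex, then $\partial\Omega$ has positive principal curvatures.
\end{lemma}
\begin{proof}
Andrews and Clutterbuck \cite[Theorem 1.5]{AC} proved that the Dirichlet ground state of a Schr\"odinger operator with convex potential, in a smooth strictly convex domain of diameter $d$, satisfies
\begin{equation}\label{ACineq}
\nabla^2\log u\le-\frac{\pi^2}{d^2}\,\mathrm{Id}.
\end{equation}
By approximation this holds in every bounded convex domain, and so in $\Omega$.

Suppose that $\partial_\tau\nu=0$ at some $x_0\in\partial\Omega$, for a unit tangent vector $\tau$. By \eqref{hess}, $\nabla^2u(x_0)\tau=0$. The geodesic of $\partial\Omega$ issuing from $x_0$ with velocity $\tau$ has zero acceleration at $x_0$. Differentiating $|\nabla u|^2=1$ twice along it, we obtain at $x_0$
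$$
0=|\nabla^2u\,\tau|^2+\nabla u\cdot\nabla u_{\tau\tau}=-u_{\tau\tau\nu},
$$
where $\tau$ and $\nu$ are now fixed vectors. At the point $x_0-s\nu$ we thus have $u=s+O(s^2)$, $u_\tau=O(s^2)$ and $u_{\tau\tau}=O(s^2)$. Hence $(\log u)_{\tau\tau}=O(s)$ as $s\to0^+$, which contradicts \eqref{ACineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $u$ be a symmetric minimizer for $\Oc$, with $b=B/2$, and set $\Omega^*:=\{u>0\}$.

\step{1} the inequality and properties (i)--(iii).

By Proposition \ref{reduction}, $\lambda_1(\Omega,B)\ge\mu(\Omega^\sharp)\ge\Oc$ whenever $|\Omega|\le c$. Using $u$ as a test function, we get $\lambda_1(\Omega^*,B)=\Oc$. By Propositions \ref{stable} and \ref{branch},
\begin{equation}\label{ident}
\sqrt{\Oc}\;\Omega^*=\Omega_{b_0},\qquad b_0:=\frac B{2\Oc}.
\end{equation}
The number $b_0$ depends only on $B$ and $c$. So the minimizer for $\Oc$ is unique up to multiples and vertical translations.

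Properties (i) and (iii) follow from Proposition \ref{exist} and Lemma \ref{mono}. The set of parameters in $[0,b_0]$ for which the stable solution is convex contains $0$ and is closed. It is open by Lemma \ref{strict}. Hence $\Omega^*$ is convex, and Lemma \ref{strict} gives (ii).

\step{2} if $\Omega$ is optimal and $\psi$ is a ground state in $\Omega$, then $|\psi|^\sharp=u$, up to a multiple and a vertical translation.

The infima defining $\mu(\Omega^\sharp)$ and $\lambda_1(\Omega,B)$ are attained in the respective form domains. Indeed, minimizing sequences are bounded in $H^1_{\rm loc}\cap L^6$ and vanish outside a fixed set of finite measure, so they are compact in $L^2$. Since $\mu(\Omega^\sharp)=\Oc$, Step 1 shows that $\Omega^\sharp=\Omega^*$ a.e., after a vertical translation. Hence $q:=|\psi|^\sharp\in H^1_0(\Omega^*)$.

Approximate $q$ in $H^1$ by nonnegative axially symmetric functions in $C_c^\infty(\Omega^*)$, and integrate \eqref{picone} with $v=u$. By Lemma \ref{cone} the right-hand side of \eqref{picone} is nonnegative; we denote it by $N$. Fatou's lemma and \eqref{slices} give
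$$
(\Oc-B)\int q^2=\int\big(|\nabla_A\psi|^2-B|\psi|^2\big)\ge\int(\alpha_-^2+q_z^2)\ge(\Oc-B)\int q^2+\int_{\Omega^*}N.
$$
So $N=0$ a.e., and equality holds in \eqref{slices}. The function $u_r+bru\le0$ is analytic off the axis and negative near the equator of $\partial\Omega^*$. It is therefore negative a.e. in $\Omega^*$. Thus $\beta>0$ a.e. in $\{q>0\}$, and $N=0$ forces $\alpha=-\beta$ and $q_z=qu_z/u$ there. It follows that $\nabla(q/u)=0$ a.e. in $\Omega^*$, and we may normalize $q=u$.

\step{3} $|\psi|$ is a translate of $u$.

Let $\rho:=|\psi|$. By the equality in \eqref{slices} and Lemma \ref{planar}, we have $\int\rho_z^2=\int u_z^2$ and $\rho(\cdot,z)=u(\cdot-a(z),z)$ for a.e. $z$, with some $a(z)\in\R^2$. Taking the Fourier transform in $x'$, we get $\hat\rho(k,z)=e^{-ik\cdot a(z)}\hat u(k,z)$, where $\hat u$ is real. Hence $|\partial_z\hat\rho|\ge|\partial_z\hat u|$ a.e., and Plancherel's theorem gives equality.

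Let $I$ be the projection of $\Omega^*$ on the axis. For small $|k|$ we have $\hat u(k,\cdot)>0$ in $I$, and for a.e. such $k$
$$
|\partial_z\hat\rho|^2=|\partial_z\hat u|^2+\hat u^2\,|\partial_z(\hat\rho/\hat u)|^2\qquad\text{a.e. in }I.
$$
So $e^{-ik\cdot a(z)}$ does not depend on $z$, for a.e. small $k$. This means that $a$ is constant.

\medskip
After a translation we thus have $u=|\psi|\in H^1_0(\Omega)$, so $\Omega^*\setminus\Omega$ has zero capacity. Then $|\Omega\setminus\Omega^*|=0$. As $\Omega$ is open and $\Omega^*$ is convex, $\Omega\subset\Omega^*$. Conversely, translations and the removal of a relatively closed set of zero capacity do not change $\lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $B$. The bottom of the spectrum of $-\Delta+B^2r^2/4$ in $\R^3$ is $B$, so $\Oc\to B$ as $c\to\infty$. By \eqref{ident} there are stable solutions with parameters arbitrarily close to $\frac12$, and Proposition \ref{branch} gives the first statement and the curve. By \eqref{vol}, $|\Omega_b|$ and $(2b)^{3/2}|\Omega_b|$ are strictly increasing. The remaining formulas restate \eqref{ident}.
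\end{proof}

\section{The optimal domain in a strong field}\label{S:strong}

In this last section $c=1$. Note that $\pi R_B^2h_B=1$ and $\pi^2/h_B^2=36\pi^4(\log B)^2/B^2$.

\begin{proof}[Proof of Theorem \ref{main3}]
By \cite[Theorem 3.1]{Ba}, the best circular cylinder of unit volume has first eigenvalue $B+(1+o(1))\pi^2/h_B^2$. Hence
\begin{equation}\label{upper}
\mathcal O_1-B\le(1+o(1))\,\pi^2/h_B^2.
\end{equation}
Fix $\delta\in\left]0,1\right[$ and let $\varrho:=(1-\delta)R_B$. The heights at which the slice of $\Omega^*$ has radius larger than $\varrho$ form an interval $]-l,l[$, and the volume constraint gives
\begin{equation}\label{length}
2l\,(1-\delta)^2\le h_B.
\end{equation}
For $|z|>l$, the Poincar\'e inequality in the disk of radius $\varrho$ gives
$$
\int_{\R^2}\gamma^2|\nabla_{x'}(u/\gamma)|^2\,dx'\ge W\int_{\R^2}u^2\,dx',\qquad W:=\varrho^{-2}e^{-b\varrho^2}=\varrho^{-2}B^{-3(1-\delta)^2}.
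$$
Let $f(z):=\|u(\cdot,z)\|_{L^2(\R^2)}$. By \eqref{energy},
$$
(\mathcal O_1-B)\int f^2\,dz\ge\int\big((f')^2+W\chi_{\{|z|>l\}}f^2\big)\,dz.
$$
So $\mathcal O_1-B\ge e$, where $e$ is the ground state energy of this square well. It is given by $l\sqrt e=\arccos\sqrt{e/W}$. Since $Wh_B^2\to\infty$, \eqref{upper} implies $e/W\to0$, and hence $l\sqrt e\to\frac\pi2$. By \eqref{length},
$$
\mathcal O_1-B\ge(1-o(1))(1-\delta)^4\,\pi^2/h_B^2.
$$
As $\delta$ is arbitrary, this proves the expansion of the eigenvalue.

From $l\sqrt e\to\frac\pi2$ and \eqref{upper} we also get $2l\ge(1-o(1))h_B$. Let $Z:=\{r<1,\ |z|<\frac12\}$. For every $\delta$, the rescaled domain thus contains $(1-\delta)Z$ when $B$ is large, and it has the same volume as $Z$. If it also contained a point at distance at least $\eps$ from $Z$, convexity would make its volume larger than $|Z|$ once $\delta$ is small with respect to $\eps$. This proves the Hausdorff convergence.
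\end{proof}

\end{document}
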